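\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,a4wide}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rema}{Remark}[section]
\numberwithin{equation}{section}

\def\g{\mathfrak{g}}
\def\HH{\mathcal{H}}
\def\GG{\mathcal{G}}
\def\MM{\mathcal{M}}
\def\RR{\mathcal{R}}
\def\EE{\mathcal{E}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\n{\mathbf{n}}
\def\e{\varepsilon}
\def\z{\zeta}

\begin{document}
\title[Prolongations and the Navier--Stokes equations]{Prolongations of Lie algebras and universality of the Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study the Lie algebra generated by the linearisations of the Euler nonlinearity on a torus of dimension two or three. Following Nagy's treatment of $3$-forms, we determine its Galerkin truncations by means of their prolongations. The main application concerns the untruncated Euler and Navier--Stokes equations, with a force confined to the lowest Fourier modes. We prove that their solution maps at any fixed time are dense, with all derivatives, among the smooth maps of the phase space. In particular one force steers finitely many distinct initial states close to arbitrary targets. We then show that, for every positive viscosity, time-periodic forces of this kind realise approximately every diffeomorphism of a closed manifold on an attracting invariant manifold. This gives uniformly hyperbolic strange attractors of arbitrarily large dimension.
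\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\mathbb{T}^d=(\R/2\pi\Z)^d$ with $d=2$ or $3$. Let $\HH$ be the Fr\'echet space of smooth, divergence-free vector fields of mean zero on $\mathbb{T}^d$, with Sobolev norms $\|\cdot\|_s$ and completions $\HH^s$. We write $\HH_N$ for the fields with Fourier support in
$$K_N=\{k\in\Z^d: 0<|k|_\infty\le N\}$$
and $P_N$ for the orthogonal projection onto $\HH_N$. An incompressible fluid of viscosity $\nu\ge0$ obeys
\begin{equation}\label{ns}
\partial_tu+\mathcal{P}(u\cdot\nabla u)=\nu\Delta u+f(t),
\end{equation}
where $\mathcal P$ is the Leray projection. A force will be called \emph{admissible} on $[0,T]$ if it belongs to $C_c^\infty((0,T),\HH_1)$, so that it acts only on the lowest modes. The map $u(0)\mapsto u(T)$ is denoted by $S^T_f$. We ask which maps can be approximated by the $S_f^T$. This contains two more familiar problems.

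The first comes from control theory. Agrachev and Sarychev \cite{AS1} proved that for $d=2$ a force on a few modes can steer one given state close to any other. The case $d=3$ is due to Shirikyan \cite{Sh} and Nersisyan \cite{Ni}, and Nersesyan \cite{Ne} controls the particle trajectories of the solution as well. In these results the force depends on the initial state. Steering many states with the same control is understood for large classes of ordinary differential equations \cite{AC,AS2}. For \eqref{ns} the force drops out of the equation for the difference of two solutions, and we know of no such result even for two states. The nearest work we know concerns one solution together with one tangent direction, for $d=2$ and a random force \cite{LLL,PR}.

The second problem goes back to Ruelle and Takens \cite{RT}, who proposed that viscous fluids have strange attractors. Such attractors have been constructed for other periodically forced parabolic equations \cite{LWY}. Very general dynamics embeds in the Euler equations on suitable manifolds of high dimension \cite{Tao,TL}. For the Navier--Stokes equations on tori, the recent preprint \cite{chaos} finds forces with a transverse homoclinic orbit. This gives positive topological entropy, but a horseshoe is not an attractor. To our knowledge no hyperbolic strange attractor was known for \eqref{ns}.

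Our main result is that every smooth map can be approximated. Here a map is smooth if its iterated directional derivatives exist and are jointly continuous.

\begin{teo}\label{main}
Let $d\in\{2,3\}$, $\nu\ge0$ and $T>0$, and let $\Psi:\HH\to\HH$ be smooth. For every compact $K\subset\HH$, all integers $r,s\ge0$ and every $\e>0$, there is an admissible force $f$ such that $S_f^T$ is defined on $K$ and
$$\|D^j(S^T_f-\Psi)(u)(v_1,\dots,v_j)\|_s<\e$$
for $0\le j\le r$ and all $u,v_1,\dots,v_j\in K$. In particular, if $u_1,\dots,u_n\in\HH$ are distinct and $w_1,\dots,w_n\in\HH$ are arbitrary, one admissible force achieves $\|S_f^T(u_i)-w_i\|_s<\e$ for all $i$.
\end{teo}

With positive viscosity the approximation is uniform on balls.

\begin{teo}\label{balls}
Let $\nu>0$ and $T>0$, let $B$ be a ball in $\HH^1$, and let $\psi:\HH_m\to\HH_m$ be smooth. For all $r,s$ there are admissible forces $f$ such that $S_f^T$ is defined on $B$ and is arbitrarily close to $\psi\circ P_m$ in $C^r(B,\HH^s)$.
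\end{teo}

For $d=3$ and $\psi=0$ this combines with global existence for small data. It gives one force, vanishing after time $T$, for which all strong solutions starting in $B$ are global. Our answer to the second problem is the following.

\begin{teo}\label{attr}
Let $d\in\{2,3\}$, $\nu>0$, $T>0$ and $r\ge1$. Let $\varphi$ be a smooth diffeomorphism of a closed manifold $M$. There are a smooth $T$-periodic force $f$ with values in $\HH_1$ and a $C^r$ embedding $\jmath:M\to\HH^1$ such that:
\begin{itemize}
\item[(i)] $S^T_f\circ\jmath=\jmath\circ\tilde\varphi$, where $\tilde\varphi$ is a diffeomorphism as close to $\varphi$ in $C^r$ as we please;
\item[(ii)] all solutions starting in a neighbourhood of $\jmath(M)$ in $\HH^1$ are global, and at the times $nT$ they approach $\jmath(M)$ exponentially fast.
\end{itemize}
In particular, for each $n\ge1$ there is such a force whose period map has an attracting torus of dimension $2n$ on which it is a transitive Anosov diffeomorphism. This attractor carries an SRB measure with $n$ positive Lyapunov exponents.
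\end{teo}

The forces we construct depend on time, and we give no bound on their size. The Ruelle--Takens problem for a time-independent force is not settled here.

The method is taken from Nagy \cite{Nagy}. He determines the Lie algebra generated by the contractions of a $3$-form (see also \cite{OR}) from two observations. The form lies in the skew-symmetric prolongation of that algebra, and a quadratic expression in the form is an algebraic curvature tensor. Irreducibility then leaves only two possibilities. We apply this scheme to the Hessian of the Euler nonlinearity, whose contractions are the operators
$$H_uv=-\mathcal P(u\cdot\nabla v+v\cdot\nabla u).$$
Since this tensor is symmetric, Cartan's classification of symmetric prolongations takes the place of Nagy's theorem. We obtain:

\begin{teo}\label{alg}
For $d\in\{2,3\}$ and $N\ge2$, the operators $P_NH_uP_N$, $u\in\HH_N$, generate the Lie algebra $\mathfrak{sl}(\HH_N)$.
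\end{teo}

This is the algebraic condition in the approach of Bedrossian, Blumenthal and Punshon-Smith \cite{BBP} to Galerkin systems. For $d=2$, $N\ge392$ and any aspect ratio it was verified with computer assistance in \cite{BP}, where the case $d=3$ is left open. The curvature tensor $[H_u,H_v]$ is what carries Theorem \ref{alg} over to the partial differential equation. Its partial traces are skew-symmetric Fourier multipliers, and these allow the force to switch off all interactions outside $K_N$.

Section 2 collects the facts we need on the nonlinearity, on prolongations and on solution maps. Theorem \ref{alg} is proved in Section 3. In Section 4 we use the curvature tensor to approximate affine maps. Theorems \ref{main} and \ref{balls} follow in Section 5, and Theorem \ref{attr} in Section 6.

\section{The Euler product and its solution maps}
\subsection{Fourier description}
We regard $u\circ v=H_uv$ as a commutative product on $\HH$ and put $F(u)=\frac12u\circ u$. Then \eqref{ns} reads $\dot u=F(u)+\nu\Delta u+f$. For $p\in\Z^d\setminus\{0\}$ let
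$$V_p=\{ae^{ip\cdot z}:a\in\C^d,\ a\cdot p=0\}.$$
We identify its elements with their amplitudes, and write $Q_p$ for the orthogonal projection onto $p^\perp$. The dot product is always bilinear. For $a\in V_p$ and $b\in V_q$ we have $a\circ b=0$ if $p$ and $q$ are collinear, and otherwise
$$a\circ b=-iQ_{p+q}\big((a\cdot q)b+(b\cdot p)a\big)\in V_{p+q}.$$
A real element $\z$ of $V_k\oplus V_{-k}$ will be called a \emph{wave} of frequency $k$. It satisfies $\z\circ\z=0$ and $\Delta\z=-|k|^2\z$.

Suppose that $p,q$ are not collinear. Let $\n$ be a unit normal to their plane in $\R^3$ and put $\delta=\n\cdot(p\times q)\ne0$. Write
$$a=a_0\n+a_1\,\n\times p,\qquad b=b_0\n+b_1\,\n\times q.$$
For $d=2$ we embed $\R^2$ in $\R^3$, and then $a_0=b_0=0$. Since $a\cdot q=a_1\delta$ and $b\cdot p=-b_1\delta$, we find
\begin{equation}\label{triad}
a\circ b=-i\delta\Big[(a_1b_0-a_0b_1)\,\n+a_1b_1\frac{|q|^2-|p|^2}{|p+q|^2}\,\n\times(p+q)\Big].
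\end{equation}
The next lemma is read off from this formula.

\begin{lema}\label{tri}
Let $p,q$ be non-collinear. Then:
\begin{itemize}
\item[(i)] the span of $V_p\circ V_q$ equals $V_{p+q}$ if and only if $|p|\ne|q|$;
\item[(ii)] if $|p|\ne|q|$ and $0\ne a\in V_p$, then $a\circ V_q\ne0$;
\item[(iii)] if $d=3$ and $0\ne a\in V_p$, then $a\circ V_q$ contains $\n$.
\end{itemize}
\end{lema}

\subsection{Prolongations of Lie algebras}
The first prolongation $\g^{(1)}$ of a subalgebra $\g\subseteq\mathfrak{gl}(W)$ consists of the symmetric bilinear maps $\beta:W\times W\to W$ with $\beta(x,\cdot)\in\g$ for all $x$. We use the following classical result \cite{Ca,KN}; the full list is reproduced in \cite{MS}.

\begin{teo}\label{cartan}
Let $W$ be a finite-dimensional complex vector space and let $\g\subseteq\mathfrak{sl}(W)$ be a complex subalgebra acting irreducibly. If $\g^{(1)}\ne0$, then $\g=\mathfrak{sl}(W)$ or $\g=\mathfrak{sp}(W,\Omega)$ for a symplectic form $\Omega$.
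\end{teo}

The other irreducible algebras with non-zero prolongation all contain the identity, and so are not trace-free.

\subsection{Attainable maps}
For integers $s\ge3$ we have the standard estimates (see \cite{Kato,Te})
\begin{equation}\label{kato}
\begin{gathered}
|\langle H_uv,v\rangle_s|\le C_s\|u\|_{s+1}\|v\|_s^2,\qquad |\langle F(v),v\rangle_s|\le C_s\|v\|_s^3,\\
\|u\circ v\|_s\le C_s\|u\|_{s+1}\|v\|_{s+1}.
\end{gathered}
\end{equation}
Thus $H_u$ generates a group on $\HH$ with $\|e^{tH_u}v\|_s\le e^{c_s|t|}\|v\|_s$. We also use the classical local theory for \eqref{ns} with smooth data and force. There is a unique maximal smooth solution, which continues as long as its $\HH^3$ norm stays bounded. The set of $(t,u)$ for which $S_f^t(u)$ is defined is open, and on it $S_f^t(u)$ and all its derivatives in $u$ are continuous.

Since solutions need not be global when $d=3$, we work with the set $\MM$ of smooth maps from open subsets of $\HH$ to $\HH$. Let $\mathsf T\Phi(u,v)=(\Phi(u),D\Phi(u)v)$. We give $\MM$ the topology generated by the sets
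$$\{\Phi:\ \mathsf T^j\Phi\text{ is defined on }K\text{ and }\mathsf T^j\Phi(K)\subset O\},$$
where $j\ge0$, $K$ is compact and $O$ is open in $\HH^{2^j}$. Convergence to an everywhere defined map means uniform convergence of each derivative on each compact set. So Theorem \ref{main} says that $\Psi$ is in the closure of the maps $S_f^T$.

Because $\mathsf T^j(\Phi\circ\Psi)=\mathsf T^j\Phi\circ\mathsf T^j\Psi$, composition is continuous in each variable separately. By the Banach--Steinhaus theorem, a pointwise convergent sequence of continuous linear maps of $\HH$ converges in $\MM$.

\begin{defi}
Let $\RR\subset[0,\infty)\times\MM$ be the closure of the set of pairs $(\tau,S_f^\tau)$, with $\tau>0$ and $f$ admissible on $[0,\tau]$. A map $\Phi$ is \emph{attainable} if $(0,\Phi)\in\RR$. The set of attainable maps is denoted by $\GG$.
\end{defi}

Admissible forces can be concatenated. By separate continuity, $\RR$ is therefore a semigroup under addition of times and composition of maps. Hence $\GG$ is a closed semigroup. Two limiting procedures will be used to produce its elements.

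\begin{lema}\label{short}
Let $\z\in\HH$ and $h\in C^\infty([0,1],\HH)$. For $\e\ge0$ let $W_\e$ be the time-one map of
\begin{equation}\label{resc}
\dot w=H_\z w+\e\big(F(w)+\nu\Delta w\big)+h(t).
\end{equation}
Then $W_\e\to W_0$ in $\MM$ as $\e\to0$. Moreover $\e^{-1}(S_0^\e-1)\to F+\nu\Delta$ in $\MM$.
\end{lema}
\begin{proof}
For $\e>0$ the field $\z+\e w$ solves \eqref{ns} with viscosity $\e\nu$ and a smooth force, so the local theory applies. Let the initial datum and the directions of differentiation range over a compact set. By \eqref{kato},
$$\tfrac{d}{dt}\|w\|_s\le C\big(1+\|w\|_s+\e\|w\|_s^2\big).$$
So for each $s\ge3$ and all small $\e$, the solution exists on $[0,1]$ and is uniformly bounded in $\HH^s$.

A derivative $y$ of $w$ with respect to the initial datum solves
$$\dot y=H_{\z+\e w}\,y+\e\nu\Delta y+\e Y,$$
where $Y$ is a sum of products of derivatives of lower order. By \eqref{kato} and induction on the order, each derivative is uniformly bounded in each $\HH^s$ for small $\e$.

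Let $w_0$ be the solution for $\e=0$. Then $w-w_0$ and each of its derivatives solve an equation $\dot y=H_\z y+O(\e)$ with $y(0)=0$. Hence they are $O(\e)$ in every norm, which proves the first claim.

For $\z=h=0$ we have $W_\e=S_0^\e$ and $w_0(t)=u$. The second claim follows from $\e^{-1}(W_\e(u)-u)=\int_0^1(F(w)+\nu\Delta w)\,dt$.
\end{proof}

The second procedure is a form of Chernoff's product formula \cite{Ch}.

\begin{lema}\label{chern}
Let $C(t)$, $0<t\le1$, be attainable linear maps of $\HH$ with $\|C(t)v\|_s\le e^{c_st}\|v\|_s$ for all $s\ge3$. Suppose that $t^{-1}(C(t)v-v)\to Zv$ in $\HH$ as $t\to0$ for every $v$, where $Z$ is bounded on each $\HH^s$. Then $e^Z\in\GG$.
\end{lema}
\begin{proof}
A telescoping sum gives
$$\|C(1/n)^nv-e^Zv\|_s\le e^{c_s}\sup_{0\le t\le1}\big\|n\big(C(1/n)-e^{Z/n}\big)e^{tZ}v\big\|_s.$$
The operators $n(C(1/n)-e^{Z/n})$ tend to zero pointwise, hence uniformly on the compact set $\{e^{tZ}v:0\le t\le1\}$. So $C(1/n)^n\to e^Z$ in $\MM$.
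\end{proof}

\section{Structure of the truncated algebras}
Fix $N\ge2$ and let $W=\HH_N\otimes\C=\bigoplus_{p\in K_N}V_p$. In this section $\circ$ denotes the truncated product $P_N(u\circ v)$ on $W$. Let $\g$ be the complex Lie algebra generated by the multiplication operators. The $\g$-invariant subspaces of $W$ are exactly the ideals of $(W,\circ)$.

\begin{pro}\label{irr}
The representation $(\g,W)$ is irreducible.
\end{pro}
\begin{proof}
Let $U\ne0$ be an ideal, and order $\Z^d$ lexicographically. Let $U_p\subseteq V_p$ consist of the $V_p$-components of those elements of $U$ that have no component of higher degree. Then $\dim U=\sum_p\dim U_p$, and $U_p\circ V_q\subseteq U_{p+q}$ whenever $p,q,p+q\in K_N$. It suffices to show that $U_p=V_p$ for all $p$.

We first show that no $U_p$ vanishes. By Lemma \ref{tri}, (ii), the property $U_p\ne0$ passes from $p$ to $p+q$ when $p,q,p+q\in K_N$ and $p,q$ are non-collinear of different lengths. Form a graph on $\{p\in K_N:|p|>1\}$ by joining non-collinear points that differ by a unit coordinate vector. The property passes along every edge, in both directions.

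This graph is connected. Indeed, every vertex can be moved outwards to the boundary of the cube, after first stepping off the axis if it lies on one, and the boundary is connected. There remain the unit vectors $p$. If $e_j\perp p$, the property passes from $p$ to $2p+e_j\in K_N$ and from $p+e_j$ to $p$. As $U_p\ne0$ for some $p$, it follows that $U_p\ne0$ for all $p$. This finishes the case $d=2$.

Let $d=3$ and $r\in K_N$. For each $j$ choose $q_j=\pm e_j$ with $|r-q_j|_\infty\le N$. If $q_j$ is not collinear with $r$, apply Lemma \ref{tri}, (iii) to $U_{r-q_j}\ne0$. It shows that $U_r$ contains the normal to the plane spanned by $r$ and $q_j$. At least two of these planes are different, so $U_r=V_r$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{alg}:}\\
Multiplication by an element of $V_q$ shifts degrees by $q\ne0$, so $\g\subseteq\mathfrak{sl}(W)$. The product is a non-zero element of $\g^{(1)}$, by the definition of $\g$. By Proposition \ref{irr} and Theorem \ref{cartan}, it remains to exclude $\g=\mathfrak{sp}(W,\Omega)$.

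In that case the trilinear form $\Omega(x\circ y,w)$ is totally symmetric. The translations of $\mathbb T^d$ are automorphisms of the product, so they normalise $\g$ and multiply $\Omega$ by a character. Thus there is $m\in\Z^d$ such that $\Omega$ pairs $V_p$ only with $V_{m-p}$. Non-degeneracy gives $m-K_N=K_N$, whence $m=0$.

Take $p=e_1+e_2$, $q=e_1-e_2$ and $r=-2e_1$. Since $|p|=|q|$, Lemma \ref{tri}, (i) shows that $V_p\circ V_q$ spans a proper subspace of $V_{-r}$. So some $0\ne c\in V_r$ satisfies $\Omega(V_p\circ V_q,c)=0$. By symmetry $\Omega(c\circ V_q,V_p)=0$. As $c\circ V_q\subseteq V_{-p}$, this forces $c\circ V_q=0$. But $|r|\ne|q|$, which contradicts Lemma \ref{tri}, (ii).

Hence $\g=\mathfrak{sl}(W)$. The real Lie algebra in the statement lies in $\mathfrak{sl}(\HH_N)$ and has complexification $\g$, so it equals $\mathfrak{sl}(\HH_N)$.\qed

\section{Curvature and attainable affine maps}
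\subsection{Translations and linearised flows}
This subsection adapts the saturation argument of \cite{AS1}, in the short-time form of \cite{GHM}, to maps. Write $\Theta_h(u)=u+h$.

\begin{pro}\label{sat}
The following maps are attainable:
\begin{itemize}
\item[(i)] $\Theta_h$, for every $h\in\HH$;
\item[(ii)] $e^{tH_\z}$, for every wave $\z$ and every $t\in\R$.
\end{itemize}
\end{pro}
\begin{proof}
Let $\EE=\{h\in\HH:\Theta_{th}\in\GG\text{ for all }t\in\R\}$, a closed linear subspace. Take $h\in\HH_1$ and $\chi\in C_c^\infty(0,1)$ with integral $1$. After rescaling time, \eqref{ns} on $[0,\e]$ with force $\e^{-1}\chi(t/\e)h$ becomes \eqref{resc} with $\z=0$ and source $\chi(t)h$. By Lemma \ref{short}, $\Theta_h\in\GG$. Thus $\HH_1\subseteq\EE$.

Now let $\z\in\EE$ be a wave. Since $F(\z)=0$, the field $w(t)=S_0^{\e t}(u+\z/\e)-\z/\e$ solves \eqref{resc} with source $\nu\Delta\z$. Using $H_\z\Delta\z=0$, Lemma \ref{short} gives
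$$\Theta_{-\z/\e}\circ S_0^\e\circ\Theta_{\z/\e}\longrightarrow\Theta_{\nu\Delta\z}\circ e^{H_\z}.$$
The limit is attainable and $\Delta\z\in\EE$, so $e^{H_\z}\in\GG$. The same applies to $t\z$.

Conjugating translations by $e^{tH_\z}$ shows that $e^{tH_\z}\EE\subseteq\EE$, and differentiating gives $H_\z\EE\subseteq\EE$. By Lemma \ref{tri}, (i), if $\EE\otimes\C$ contains $V_p$ and $V_q$, with $p,q$ non-collinear of different lengths, then it contains $V_{p+q}$.

Suppose that $k$ has at least two non-zero coordinates and that $|k_i|\ge2$ for some $i$. Write $k=p+q$ with $q=\operatorname{sgn}(k_i)e_i$. Then $p$ has at least two non-zero coordinates and a smaller $\ell^1$ norm. By induction, $V_k\subset\EE\otimes\C$ for all $k$ off the axes. On the axes we use $me_i=(me_i+e_j)-e_j$ with $j\neq i$. As $\EE$ is closed, $\EE=\HH$, and both claims follow.
\end{proof}

\begin{rema}
The space of forces is used only in this proof, so any set of modes that generates $K_1$ by the rule above will do. For $d=2$ the four modes $\pm(1,0),\pm(1,1)$ suffice. They give in turn $(0,1)$, $(2,1)$, $(2,0)$, $(2,-1)$ and $(1,-1)$.
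\end{rema}

\subsection{Partial traces of the curvature}
The connection on $\HH$ with constant Christoffel symbols $H$ is torsion free, and its curvature is
$$R(u,v)=[H_u,H_v].$$
This is the counterpart of the tensor that \cite{Nagy} attaches to a $3$-form. For $k\in\Z^d\setminus\{0\}$ put
$$Z_k=\sum_aR\big(a\cos(k\cdot z),\,a\sin(k\cdot z)\big),$$
where $a$ runs over an orthonormal basis of $k^\perp\subset\R^d$. The use of such diagonal commutators for two-dimensional Galerkin systems is due to \cite{BP}.

\begin{lema}\label{curv}
Each summand of $Z_k$ is a bounded Fourier multiplier. The sum acts on $V_p$ as $i\,m_k(p)$, where $m_k(p)=0$ if $p$ and $k$ are collinear, and otherwise
\begin{equation}\label{mult}
m_k(p)\,b=\frac{2\,(k\cdot p)(|p|^2-|k|^2)}{|p-k|^2\,|p+k|^2}\,(k\cdot b)\,Q_pk.
\end{equation}
\end{lema}
\begin{proof}
Let $H_\pm$ be multiplication by $ae^{\pm ik\cdot z}$. The summand is $\frac i2[H_+,H_-]$. It preserves each $V_p$, and vanishes on it if $p$ and $k$ are collinear.

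Otherwise let $\n$ be a unit normal to $k$ and $p$, put $\delta=\n\cdot(k\times p)$, and write $a=a_0\n+a_1\n\times k$. For $q\in p+\Z k$ use the coordinates $(b_0,b_1)$ on $V_q$ from Section 2.1. By \eqref{triad}, the map $H_\pm:V_q\to V_{q\pm k}$ has matrix
$$-i\delta\begin{pmatrix}a_1&\mp a_0\\0&a_1\kappa_\pm(q)\end{pmatrix},\qquad \kappa_\pm(q)=\frac{|q|^2-|k|^2}{|q\pm k|^2}.$$
For $d=2$ only the lower right entry is present. Multiplying out, we get on $V_p$
$$[H_+,H_-]=\delta^2\begin{pmatrix}0&a_0a_1\big(\kappa_+(p)+\kappa_-(p)-2\big)\\[1mm]0&a_1^2\,\dfrac{4|k|^2(k\cdot p)(|p|^2-|k|^2)}{|p|^2\,|p-k|^2\,|p+k|^2}\end{pmatrix}.$$
As $p\to\infty$ we have $\delta=O(|p|)$ and $\kappa_\pm(p)=1+O(|p|^{-1})$, while $|b_1|\le|b|/|p|$. So this multiplier is bounded.

Summing over $a$ gives $\sum a_0a_1=0$ and $\sum a_1^2=|k|^{-2}$. The sum is therefore a multiple of the orthogonal projection of $V_p$ onto $\n\times p$. This vector is parallel to $Q_pk$, and $|Q_pk|^2=\delta^2/|p|^2$. Formula \eqref{mult} follows.
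\end{proof}

Each $m_k(p)$ is real and symmetric on $p^\perp$, and $m_k(-p)=-m_k(p)$. Thus real linear combinations of the $Z_k$ generate isometries of every $\HH^s$. On finitely many modes these combinations can be prescribed at will.

\begin{lema}\label{span}
Let $\Sigma\subset\Z^d\setminus\{0\}$ be finite and contain no pair $\pm p$. The families $(m_k(p))_{p\in\Sigma}$, $k\in\Z^d\setminus\{0\}$, span $\bigoplus_{p\in\Sigma}S^2(p^\perp)$ over $\R$.
\end{lema}
\begin{proof}
Let $(A_p)$ be orthogonal to all these families, and extend $A_p$ by zero on $p$. Then
$$\sum_{p\in\Sigma}\frac{(k\cdot p)(p\cdot p-k\cdot k)\,(k\cdot A_pk)}{\big((k-p)\cdot(k-p)\big)\big((k+p)\cdot(k+p)\big)}=0$$
for all but finitely many $k\in\Z^d$. So this is an identity of rational functions on $\C^d$.

Fix $p\in\Sigma$ and a small real vector $0\ne\eta\perp p$, and put $\xi=\eta+i|\eta|\,p/|p|$. Then $\xi\cdot\xi=0$ and $p\cdot\xi\ne0$. Multiply the identity by $(k-p)\cdot(k-p)$ and evaluate at $k=p+\xi$. The remaining denominators are non-zero because $\eta$ is small. Only the term indexed by $p$ survives, and it gives
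$$(|p|^2+p\cdot\xi)(p\cdot\xi)(\eta\cdot A_p\eta)=0.$$
Hence $\eta\cdot A_p\eta=0$, and so $A_p=0$.
\end{proof}

\begin{pro}\label{signs}
Let $\sigma:\Z^d\setminus\{0\}\to\{\pm1\}$ be even. The Fourier multiplier acting on $V_p$ by $\sigma(p)$ is attainable.
\end{pro}
\begin{proof}
Let $X=H_{a\cos(k\cdot z)}$ and $Y=H_{a\sin(k\cdot z)}$. Applying Duhamel's formula twice gives, on $\HH$,
$$e^{tX}e^{tY}-e^{tY}e^{tX}=\int_0^t\!\!\int_0^te^{(t-\alpha)X}e^{(t-\beta)Y}[X,Y]\,e^{\beta Y}e^{\alpha X}\,d\alpha\,d\beta.$$
By Lemma \ref{curv}, $[X,Y]$ is bounded on each $\HH^s$. Hence
$$e^{-tX}e^{-tY}e^{tX}e^{tY}=1+t^2B_t,$$
where $B_t$ is bounded on each $\HH^s$, $s\ge3$, uniformly for bounded $t$, and $B_t\to[X,Y]$ pointwise as $t\to0$. The left-hand side is attainable by Proposition \ref{sat}.

Let $Z=\sum c_kZ_k$ be a finite real combination. Let $C(t)$ be the product over $k$ and $a$ of these commutators, taken at time $\sqrt{|c_k|t}$ and with $X,Y$ exchanged when $c_k<0$. Lemma \ref{chern} applies and gives $e^Z\in\GG$.

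By Lemma \ref{span}, for each $n$ we can choose $Z$ so that $e^Z$ acts by $\sigma(p)$ on $V_p$ for all $p\in K_n$. These maps are isometries of every $\HH^s$. So they converge pointwise to the required multiplier as $n\to\infty$.
\end{proof}

\subsection{Truncation}
We now average over sign changes in order to decouple the high modes. Averaging is used for a similar purpose in the control of Schr\"odinger equations \cite{CMSB}.

\begin{pro}\label{affine}
For every $m$, every linear map $L$ of $\HH_m$ and every $h\in\HH$, the map $u\mapsto LP_mu+h$ is attainable.
\end{pro}
\begin{proof}
Let $N\ge2$, let $\z$ be a wave of frequency $k\in K_N$, and put $X=H_\z$. It maps $V_p$ to $V_{p+k}\oplus V_{p-k}$, and annihilates $V_p$ if $p$ and $k$ are collinear.

For $p$ not collinear with $k$, the sets $p+\Z k$ and $-p+\Z k$ are disjoint. So there is an even sign function $\sigma$ with $\sigma(p+k)=-\sigma(p)$ for all such $p$. Let $J_1$ and $J_2$ be the multipliers equal to $1$ on $K_N$ and, outside $K_N$, to $-1$ and $\sigma$ respectively. By Proposition \ref{signs}, the group $\mathcal J=\{1,J_1,J_2,J_1J_2\}$ lies in $\GG$.

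Consider a block $V_p\to V_{p\pm k}$ of $X$. Conjugation by $J_1$ changes its sign if exactly one of the two frequencies is in $K_N$. Conjugation by $J_2$ changes its sign if neither is. Consequently
$$\tfrac14\sum_{J\in\mathcal J}JXJ=P_NXP_N.$$
Lemma \ref{chern}, applied to $C(t)=\prod_{J\in\mathcal J}Je^{tX/4}J$, shows that $\exp(P_NXP_N)\in\GG$. The same holds for all real multiples of $\z$.

Waves span $\HH_N$, so by Theorem \ref{alg} these one-parameter groups generate $SL(\HH_N)$. Thus $\GG$ contains $SL(\HH_N)$, acting as the identity on $\HH_N^\perp$, for every $N\geq2$.

Let $L\in GL(\HH_m)$ and $n>m$. Extend $L$ by multiplying one wave of frequency $ne_1$ by $(\det L)^{-1}$, and by the identity on the remaining orthogonal complement. This extension lies in $SL(\HH_n)$, and converges pointwise to $LP_m+(1-P_m)$ as $n\to\infty$. The limit is therefore attainable. By density the same is true for every linear map $L$ of $\HH_m$.

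Applying this to $LP_m$ on $\HH_N$ gives $LP_m+(1-P_N)\in\GG$ for all $N\ge m$. Letting $N\to\infty$ we get $LP_m\in\GG$. Translations are supplied by Proposition \ref{sat}.
\end{proof}

\section{Density of the solution maps}
Polynomials are built from affine maps and one multiplication. The multiplication will come from a short period of free evolution.

\begin{pro}\label{all}
Every smooth map $\Psi:\HH\to\HH$ is attainable.
\end{pro}
\begin{proof}
Call a smooth map $\psi:\R^a\to\R^b$ \emph{realisable} if $\iota\circ\psi\circ\ell\in\GG$ for all $m$, all linear $\ell:\HH\to\R^a$ factoring through $P_m$, and all linear $\iota:\R^b\to\HH_m$. Affine maps are realisable by Proposition \ref{affine}. Limits in $C^\infty_{loc}$ of realisable maps are realisable. So are compositions, as one sees by inserting maps $\iota',\ell'$ with $\ell'\iota'=1$ between the two factors.

We claim that $\mu(x)=(x,x_1x_2)$ is realisable on $\R^a$ for $a\ge2$. For $p$ in the plane of $e_1,e_2$ put $\z_p=(e_3\times p)\cos(p\cdot z)$, and define
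$$\iota_0(x)=x_1\z_{e_1}+x_2\z_{e_1+e_2}+\sum_{j=3}^ax_j\z_{je_2}.$$
The only two frequencies here with sum $r=2e_1+e_2$ are $e_1$ and $e_1+e_2$. By \eqref{triad}, the component of $F(\iota_0x)$ in $V_r\oplus V_{-r}$ is $x_1x_2$ times a fixed non-zero wave.

So there is a linear form $\ell_1$, depending only on that component, with $\ell_1F(\iota_0x)=x_1x_2$ and $\ell_1\iota_0=\ell_1\Delta\iota_0=0$. Let $\ell_0$ be a left inverse of $\iota_0$ that factors through some $P_m$. Lemma \ref{short} gives
$$(\ell_0,\e^{-1}\ell_1)\circ S_0^\e\circ\iota_0\longrightarrow\mu\qquad\text{in }C^\infty_{loc}.$$
For any $\iota$ and $\ell$ as above, Proposition \ref{affine} shows that $\RR$ contains the pair
$$\big(\e,\ \iota\circ(\ell_0,\e^{-1}\ell_1)\circ S_0^\e\circ\iota_0\circ\ell\big).$$
Letting $\e\to0$ proves the claim.

Affine maps can copy, permute and combine coordinates, and $\mu$ appends a product. Hence every polynomial map is realisable, and by density so is every smooth map. It follows that $P_m\circ\Psi\circ P_m\in\GG$ for all $m$. These maps converge to $\Psi$ in $\MM$, since $P_m\to1$ uniformly on compact sets.
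\end{proof}

\noindent{\bf Proof of Theorem \ref{main}:}\\
It remains to adjust the time. Let $\tau>0$. The map $S_0^\tau$ is smooth near its fixed point $0$, with derivative $e^{\nu\tau\Delta}$ there. Therefore, as $\alpha\to0$,
$$\Psi\circ\big(\alpha^{-1}e^{-\nu\tau\Delta}P_m\big)\circ S_0^\tau\circ(\alpha P_m)\longrightarrow\Psi\circ P_m\qquad\text{in }\MM.$$
All factors except $S_0^\tau$ are attainable, so $(\tau,\Psi\circ P_m)\in\RR$. Letting $m\to\infty$ gives $(\tau,\Psi)\in\RR$ for every $\tau>0$.

Let $\mathcal U$ be a neighbourhood of $\Psi$. Each $\mathsf T^jS_0^t(\cdot)$ is jointly continuous on an open set containing $t=0$. By compactness there are $t_0\in(0,T)$ and a neighbourhood $\mathcal V$ of $\Psi$ such that $S_0^t\circ\mathcal V\subset\mathcal U$ for $0\le t\le t_0$. Since $(T-t_0/2,\Psi)\in\RR$, we can find $\tau\in(T-t_0,T)$ and an admissible $f$ with $S_f^\tau\in\mathcal V$. Extending $f$ by zero, we get $S_f^T\in\mathcal U$.

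For the last assertion choose a continuous linear form $\ell$ that separates the $u_i$. Then take $\Psi=\sum_i(\lambda_i\circ\ell)\,w_i$, where the $\lambda_i$ are the Lagrange polynomials of the points $\ell(u_i)$.\qed

\medskip
\noindent{\bf Proof of Theorem \ref{balls}:}\\
We use the standard theory of strong solutions for $\nu>0$ \cite{He,Te}. The solution maps are smooth on open subsets of $\HH^1$. There is $\tau_0>0$ such that, for $\tau\le\tau_0$, the map $S_0^\tau$ is defined on $B$ and each of its derivatives is bounded there uniformly in $\tau$. For $\tau>0$, the map and its derivatives are also bounded on $B$ as maps into each $\HH^s$.

The map $P_m(F+\nu\Delta)$ is a continuous polynomial on $\HH^1$. Integrating the equation gives $P_mS_0^\tau-P_m=O(\tau)$ in $C^r(B,\HH_m)$. Fix $\tau\in(0,T)$ so small that $\psi\circ P_m\circ S_0^\tau$ is close to $\psi\circ P_m$ in $C^r(B,\HH^s)$.

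The values
$$D^jS_0^\tau(u)(v_1,\dots,v_j),\qquad u\in B,\quad\|v_i\|_1\le1,\quad 0\le j\le r,$$
form a bounded subset of $\HH$, which has compact closure $K$. Apply Theorem \ref{main} to $\Psi=\psi\circ P_m$ and $K$, with time $T-\tau$. By the chain rule, we obtain $f$ such that $S_f^{T-\tau}\circ S_0^\tau$ is as close as we wish to $\psi\circ P_m\circ S_0^\tau$ in $C^r(B,\HH^s)$. The required force is zero on $[0,\tau]$, followed by $f$.\qed

\section{Attractors of periodically forced flows}
We approximate a map that collapses a neighbourhood of $M$ onto $M$, and then apply the graph transform \cite{HPS}. As the phase space has infinite dimension, we include the argument. All norms in this section are those of $\HH^1$.

\medskip
\noindent{\bf Proof of Theorem \ref{attr}:}\\
Embed $M$ in some $\HH_m$. Let $\pi$ be the nearest-point projection onto $M$, defined near $M$ in $\HH^1$. It factors through $P_m$. So $\varphi\circ\pi$ agrees near $M$ with $\psi\circ P_m$, for some smooth $\psi:\HH_m\to\HH_m$.

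For small $\eta>0$ let
$$O=\{x+y:x\in M,\ \|y\|\le\eta\},$$
and let $\mathcal S$ be the set of maps $\gamma:M\to\HH^1$ with $\|\gamma\|_{C^{r+1}}\le\eta$. We fix $\eta$ so small that the maps $x\mapsto\varphi\pi(x+\gamma(x))$, $\gamma\in\mathcal S$, lie well inside a $C^1$-neighbourhood of $\varphi$ consisting of diffeomorphisms with uniformly bounded inverse derivative.

By Theorem \ref{balls} there is an admissible $f$ such that $S=S_f^T$ is $\e$-close to $\varphi\circ\pi$ in $C^{r+1}(O,\HH^1)$. Its periodic extension is smooth. Put
$$g=\pi\circ S,\qquad b=S-g.$$
Then $g-\varphi\circ\pi$ and $b$ have $C^{r+1}$ norm at most $C\e$ on $O$. Here and below $C$ is independent of $\e$, and $\e$ is small. In particular $S(O)\subset O$, so solutions starting in $O$ are global.

For $\gamma\in\mathcal S$, the map $g_\gamma(x)=g(x+\gamma(x))$ is a diffeomorphism of $M$, and its inverse is bounded in $C^{r+1}$ by $C$. Define $\Gamma\gamma$ by
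$$\Gamma\gamma\,(g_\gamma(x))=b(x+\gamma(x)).$$
Then $\|\Gamma\gamma\|_{C^{r+1}}\le C\e\le\eta$, so $\Gamma$ preserves $\mathcal S$. Both $b$ and $\Gamma\gamma$ have Lipschitz constant at most $C\e$, and $g$ has Lipschitz constant at most $C$. Comparing both terms below with $b(x+\gamma(x))$, we obtain
\begin{equation}\label{contr}
\|b(x+y)-\Gamma\gamma\,(g(x+y))\|\le C\e\,\|y-\gamma(x)\|
\end{equation}
for $x\in M$ and $\|y\|\le\eta$.

Taking $y=\gamma'(x)$ with $\gamma'\in\mathcal S$ shows that $\Gamma$ is a contraction in the uniform norm. The iterates $\Gamma^n0$ converge uniformly and are bounded by $C\e$ in $C^{r+1}$. By interpolation they converge in $C^r$ to a map $\gamma$ with $\|\gamma\|_{C^r}\le C\e$.

Put $\jmath(x)=x+\gamma(x)$ and $\tilde\varphi=g_\gamma$. Then $\jmath$ is an embedding, and $\tilde\varphi$ is a diffeomorphism at $C^r$-distance at most $C\e$ from $\varphi$. Passing to the limit in the definition of $\Gamma$ gives $S\circ\jmath=\jmath\circ\tilde\varphi$. This proves (i).

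Given $x_0+y_0\in O$, define $x_{n+1}=g(x_n+y_n)$ and $y_{n+1}=b(x_n+y_n)$, so that $S^n(x_0+y_0)=x_n+y_n$. The estimate \eqref{contr} passes to the limit, with $\Gamma\gamma=\gamma$. It gives
$$\|S^n(x_0+y_0)-\jmath(x_n)\|=\|y_n-\gamma(x_n)\|\le2\eta\,(C\e)^n,$$
which proves (ii).

Finally let $r=2$, and let $\varphi$ be the product of $n$ hyperbolic automorphisms of the $2$-torus. By structural stability, $\tilde\varphi$ is a $C^2$ Anosov diffeomorphism conjugate to $\varphi$, with unstable bundle of rank $n$. It is transitive, and so it has an SRB measure \cite{Bo}. This measure has $n$ positive Lyapunov exponents.\qed

\begin{rema}
The same argument applies to any property that is open in some $C^r$ topology and holds for some diffeomorphism of a closed manifold. For instance, $\tilde\varphi$ can have a Smale solenoid, the type of attractor considered in \cite{RT}, or persistent homoclinic tangencies.
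\end{rema}

\end{document}
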